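\documentclass[11pt]{amsart}
\usepackage[letterpaper,top=1.25in,bottom=1in,left=1in,right=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\NN}{\mathbf N}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}

\title{Flips and trits connect the dimer covers of a box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
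The dimer covers of a planar rectangle are connected by flips, which rotate a pair of parallel dimers. In three dimensions flips are not enough, and Milet and Saldanha asked whether one further move, the trit, suffices for boxes. We prove that it does. Any two dimer covers of an $a\times b\times n$ box, with $a$ even, are joined by at most $12a^2b^2n$ flips and trits. This confirms a conjecture stated by Hartarsky, Lichev and Toninelli.

The method comes from the work of Kenyon and Wolfram on the multinomial dimer model. The gauge equation of their large $N$ limit forces the amount of vertical flow to be a convex function of the height. We prove an exact counterpart of this at $N=1$. Two adjacent floors form a cover with multiplicities at most two. Its flow has either a path along which local moves reduce the vertical dimers, or a gauge function which implies the convexity inequality.

We also obtain connectivity for a family of cylinders and for $N$-dimer covers of boxes, and we show that the critical gauge of a box is determined by a local maximality condition.
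\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a finite graph. A \emph{dimer cover} of $G$ is a set of disjoint edges, called dimers, whose union contains every vertex. For a subgraph of $\Z^d$ this is the same thing as a tiling by dominoes. A \emph{local move} replaces a few neighboring dimers by others that cover the same vertices.

The first question about a family of local moves is whether it connects all the dimer covers of a region. The answer decides whether the corresponding Markov chain samples the dimer model or only a part of it.

In two dimensions one move is enough. A \emph{flip} replaces two opposite edges of a unit square by the other two, and the height function shows that flips connect the covers of any simply connected region \cite{Thurston,STCR}.

In three dimensions there is no height function, and the $3\times3\times2$ box already has covers which admit no flip. Milet and Saldanha \cite{MS1,MS2} studied a flip invariant called the \emph{twist}; see \cite{FHNQ} for an earlier invariant of this kind. They also studied a second move, the \emph{trit}, which rearranges three mutually perpendicular dimers in a unit cube and changes the twist by one. They asked whether flips and trits connect the covers of every box. The question was repeated in \cite{FKMS} and \cite[Section 9]{CSW}, was stated as \cite[Conjecture 1]{HLT}, and is listed as open in the survey \cite{KS}.

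Several partial results are known. The answer is yes for boxes with a side of length two \cite{MS1}. Freire, Klivans, Milet and Saldanha \cite{FKMS} proved connectivity after refining the covers sufficiently many times. For suitable fixed bases, Saldanha proved connectivity after adding extra floors \cite{Sal1}, and showed that almost all covers lie in one component as the height goes to infinity \cite{Sal2}. Hartarsky, Lichev and Toninelli \cite{HLT} proved that every cover of a box with sides at least two admits a flip or a trit. They also gave lower bounds on the sizes of components when somewhat longer moves are allowed.

Any proof has to use the global shape of the region. The $8\times8\times4$ torus has a cover which admits no move \cite{FKMS}, and so do some contractible regions \cite{KS}. Even in a cube there are covers in which every available move lies near a single line \cite{HLT}.

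\subsection{Connectivity under flips and trits}

Write $[n]=\{1,\dots,n\}$. A box has a dimer cover exactly when one of its sides is even, and we take this side to be the first.

\begin{thm}[See Theorem~\ref{thm:box}]\label{thm:intro}
Let $a,b,n\geq1$ with $a$ even. Any two dimer covers of $[a]\times[b]\times[n]$ are joined by a sequence of at most $12a^2b^2n$ flips and trits.
\end{thm}

For a cube of even side $n$ the bound is $12n^5$, to be compared with the lower bound $n^2(n^2-1)/54$ of \cite{HLT}. The proof constructs the sequence by repeated searches for a path in a directed graph. It also applies to cylinders over simply connected unions of $2\times2$ blocks (Theorem~\ref{thm:blocks}).

The twist is unchanged by a flip and changes by $\pm1$ under a trit \cite{MS2}, so the following is immediate.

\begin{cor}
The twists of the dimer covers of a box form an interval of integers.
\end{cor}

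\subsection{Convexity from the gauge equation}\label{sec:motivation}

Our approach comes from the paper \cite{KW} of Kenyon and Wolfram on the multinomial dimer model, an instance of the multinomial tiling model of \cite{KP}. That paper does not study local moves. It treats covers with multiplicity $N$ as discrete flows, and shows that as $N\to\infty$ the optimal flow is determined by a scalar \emph{gauge function} $H$. In the scaling limit the flow satisfies
\begin{equation}\label{eq:gaugePDE}
\omega=\nabla F(\nabla H),\qquad \dv\omega=0,
\end{equation}
where $F$ is the free energy, a smooth convex function.

The following computation suggests what to prove; it is not used in the proofs. A flow which is optimal only against local perturbations should satisfy \eqref{eq:gaugePDE} near each point. Suppose that $\omega$ does so, that it is smooth on a closed box in $\R^3$, and that it is tangent to the faces. Then $D\omega=(D^2F)(D^2H)$ is the product of a positive semidefinite matrix and a symmetric matrix, so its eigenvalues are real. Using $\dv\omega=0$,
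\[
\sum_{i,j}\partial_i\partial_j(\omega_i\omega_j)=\tr\big((D\omega)^2\big)\geq0 .
\]
Integrate over a horizontal slice. The boundary terms vanish because $\omega$ is tangent to the faces, which leaves
\begin{equation}\label{eq:continuum}
\frac{\dd^2}{\dd x_3^2}\int\omega_3^2\,\dd x_1\dd x_2\geq0 .
\end{equation}
The integral is zero at the top and bottom of the box, so it is zero everywhere. Thus a locally optimal flow has no vertical component. The identity used here is the classical one for the pressure of an incompressible fluid, and the sign argument is close to McCann's displacement convexity \cite{McCann}.

An approximate version of \eqref{eq:continuum} would not be enough, since errors at the scale of one move accumulate over a large box. The main step of this paper is an exact version for ordinary dimer covers.

\begin{thm}[Informal version; see Theorem~\ref{thm:convex}]\label{thm:convex_intro}
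Let $u_t$ count the vertical dimers between floors $t$ and $t+1$ of a dimer cover of a box. If $2u_t>u_{t-1}+u_{t+1}$, then flips and trits within these two floors can decrease $u_t$.
\end{thm}

This is true as stated when both sides of the base are even. If the second side is odd, the dimers above two corners of the base must be counted with half weight. The proof has three parts.
\begin{itemize}
\item We superimpose the two floors. The result is an $\NN$-dimer cover of the base with multiplicities $0$, $1$ and $2$, and as in \cite{KW} we turn it into a flow whose divergence records the multiplicities. The projection of two floors is due to Milet and Saldanha \cite{MS1}. Our flow lives on a checkerboard of plaquettes, the one used in domino shuffling \cite{EKLP}.
\item We show that a directed path of this flow between two vertical dimers of opposite parity can be used to remove both of them, with at most three moves per plaquette. This may involve creating other vertical dimers temporarily.
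\item If no such path exists, the flow has a gauge function with values in $\{0,1\}$, and summation by parts gives convexity. This is the alternative between a path and a cut of Ford and Fulkerson \cite{FF}. The cut is evaluated by the divergence theorem, as the obstructions to Hall's condition are in the patching theorem of \cite{KW}.
\end{itemize}
The closest earlier idea that we know is in \cite{HLT}, where second differences of the numbers of vertical dimers are used to count the short alternating cycles in a given cover. Here a failure of convexity produces a sequence of moves which makes definite progress.

\subsection{The multinomial model}

Theorem~\ref{thm:intro} has two consequences for the model which suggested it. For every $N$, flips and trits connect the $N$-dimer covers of a box, so the local Markov chain for the multinomial measure is irreducible (Corollary~\ref{cor:N}). At $N=\infty$, a fractional cover whose entropy cannot be increased by a flip or a trit must be given by the critical gauge (Corollary~\ref{cor:critical}).

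\bigskip

\noindent\textbf{Outline of paper}: Section~\ref{sec:background} defines the moves and the regions. Section~\ref{sec:flow} constructs the flow of two adjacent floors, and Section~\ref{sec:moves} converts its directed paths into moves. Section~\ref{sec:convex} proves the convexity theorem. Section~\ref{sec:connect} deduces connectivity and its corollaries, and Section~\ref{sec:questions} lists some remaining problems.

\section{Background and preliminaries}\label{sec:background}

We identify a subset of $\Z^2$ or $\Z^3$ with the subgraph it induces.

\subsection{Definition of the dynamics}

\subsubsection{$\NN$-dimer covers.}
Let $G=(V,E)$ be a finite bipartite graph and let $\NN=(N_v)_{v\in V}$ be nonnegative integers. Following \cite{KW}, an \emph{$\NN$-dimer cover} is a function $M:E\to\{0,1,2,\dots\}$ with $\sum_{e\ni v}M_e=N_v$ for all $v$. If $N_v=N$ for all $v$, we call $M$ an \emph{$N$-dimer cover}. Dimer covers are the case $N=1$.

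\subsubsection{Flips and trits.}
An \emph{elementary cycle} of $\Z^3$ is either a unit square, or the $6$-cycle which remains when two antipodal vertices are deleted from a unit cube. An \emph{elementary vector} $\chi$ is a function on edges which is alternately $+1$ and $-1$ around an elementary cycle of $G\subset\Z^3$, and is zero elsewhere. A \emph{move} replaces a cover $M$ by $M+\chi$, provided that $M+\chi\geq0$. The move is a \emph{flip} if the cycle is a square and a \emph{trit} otherwise. The inverse of a move is a move.

\subsection{Cells and admissible bases}

A vertex $v=(i,j)\in\Z^2$ is \emph{even} or \emph{odd} according to the parity of $i+j$, and we set $\sgn(v)=(-1)^{i+j}$. The plaquette $\{i,i+1\}\times\{j,j+1\}$ is \emph{shaded} if $i+j$ is odd. Each edge of $\Z^2$ lies in exactly one shaded plaquette, and each vertex lies in exactly two.

Let $D\subset\Z^2$ be finite. A \emph{cell} of $D$ is an intersection of $D$ with a shaded plaquette which has at least two vertices. Every edge of $D$ lies in exactly one cell. Let $m(v)\leq2$ be the number of cells containing $v$, and for $S\subset D$ put
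\[
m(S)=\sum_{v\in S}m(v).
\]
Since cells have at least two vertices, there are at most $m(D)/2\leq|D|$ of them.

\begin{definition}\label{def:admissible}
The set $D$ is \emph{admissible} if
\begin{enumerate}[(i)]
\item every cell has as many even vertices as odd ones, so it is an edge or a whole plaquette;
\item $m(v)\geq1$ for all $v\in D$;
\item at most one even vertex and at most one odd vertex have $m(v)=1$.
\end{enumerate}
We call the vertices with $m(v)=1$ \emph{exceptional}.
\end{definition}

\begin{lemma}\label{lem:admissible}
The rectangle $[a]\times[b]$ is admissible whenever $a$ is even. So is any finite union of blocks $\{2k-1,2k\}\times\{2l-1,2l\}$.
\end{lemma}

\begin{proof}
A plaquette which meets the rectangle does so in a vertex, an edge or the whole plaquette. The plaquette with lower left corner $(i,j)$ meets it in a single vertex exactly when $i\in\{0,a\}$ and $j\in\{0,b\}$. As $a$ is even, such a plaquette is shaded exactly when $j=b$ and $b$ is odd. Hence $m\equiv2$ if $b$ is even. If $b$ is odd, then $m=1$ at the even vertex $(1,b)$ and at the odd vertex $(a,b)$, and $m=2$ elsewhere.

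For the second claim, note that a shaded plaquette consists of two parallel edges, each contained in a block. So it meets a union of blocks in zero, one or both of these edges. This gives (i) and $m\equiv2$.
\end{proof}

\section{Comparing adjacent floors via flows}\label{sec:flow}

From now until the end of Section~\ref{sec:convex}, $D$ is admissible and $\tau$ is a dimer cover of the cylinder $D\times[n]$.

\subsection{The projected cover}

\emph{Floor} $t$ is the set $D\times\{t\}$. Let $\tau_t$ be the set of dimers of $\tau$ contained in floor $t$, regarded as edges of $D$. We call these dimers \emph{horizontal} and all others \emph{vertical}. Define
\[
S_t=\{v\in D:\ (v,t)\text{ is matched to }(v,t+1)\},\qquad S_0=S_n=\emptyset .
\]
Then $S_{t-1}$ and $S_t$ are disjoint, and $\tau_t$ is a dimer cover of $D\setminus(S_{t-1}\cup S_t)$.

Fix $t$ with $1\leq t\leq n-1$. Borrowing a word from \cite{MS1}, we call the vertices of $S_t$ \emph{jewels}. Superimposing the two floors gives
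\[
M=\one_{\tau_t}+\one_{\tau_{t+1}} ,
\]
which is an $\NN$-dimer cover of $D$ with multiplicities
\begin{equation}\label{eq:N}
N_v=2-2\cdot\one_{S_t}(v)-r(v),\qquad\text{where } r=\one_{S_{t-1}}+\one_{S_{t+1}} .
\end{equation}
In particular $N_v=0$ at a jewel. For a cell $Q$ and a vertex $v\in Q$, let
\[
M(v,Q)=\sum_{e:\ v\in e\subset Q}M_e\ \in\{0,1,2\}.
\]
We say that $v$ is \emph{full in $Q$} if $M(v,Q)=2$. This means that on both floors, $v$ is matched horizontally to a vertex of $Q$.

\subsection{The flow and its divergence}

Let $\Gamma$ be the bipartite graph whose nodes are the vertices of $D$ and the cells of $D$, with $v$ adjacent to $Q$ when $v\in Q$. Define a flow on $\Gamma$ by
\begin{equation}\label{eq:phi}
\varphi(v,Q)=\sgn(v)\big(1-M(v,Q)\big),\qquad \varphi(Q,v)=-\varphi(v,Q).
\end{equation}
It takes values in $\{-1,0,1\}$. We write $x\to y$ if $\varphi(x,y)=1$, and \emph{directed paths} are paths which follow these arrows. The divergence of $\varphi$ at a node $x$ is $\dv\varphi(x)=\sum_{y\sim x}\varphi(x,y)$.

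\begin{lemma}\label{lem:div}
For every cell $Q$ and every vertex $v\in D$,
\[
\dv\varphi(Q)=0,\qquad \dv\varphi(v)=\sgn(v)\big(m(v)-N_v\big).
\]
\end{lemma}

\begin{proof}
We have $\sum_{v\in Q}\sgn(v)=0$ by Definition~\ref{def:admissible}(i). We also have $\sum_{v\in Q}\sgn(v)M(v,Q)=0$, because each edge in $Q$ has one endpoint of each parity. This gives the first identity. Each edge at $v$ lies in exactly one cell, so $\sum_{Q\ni v}M(v,Q)=N_v$, which gives the second.
\end{proof}

Away from the exceptional vertices, an even jewel is a source of strength two and an odd jewel is a sink of strength two. The vertical dimers of $S_{t-1}$ and $S_{t+1}$ are sources or sinks of strength one. This factor of two is the one in Theorem~\ref{thm:convex_intro}.

\section{Moving vertical dimers}\label{sec:moves}

All moves in this section take place within floors $t$ and $t+1$, so they do not change $S_s$ for $s\neq t$. We write $\triangle$ for symmetric difference.

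\subsection{Moves in one cell}

\begin{lemma}\label{lem:cell}
Let $v,w$ be distinct vertices of a cell $Q$. Suppose that one of the following holds:
\begin{enumerate}[(a)]
\item $v$ and $w$ have the same parity, one is a jewel, and the other is full in $Q$;
\item $v$ and $w$ have opposite parity and both are jewels;
\item $v$ and $w$ have opposite parity and both are full in $Q$.
\end{enumerate}
Then there is a sequence of at most three moves, all inside $Q\times\{t,t+1\}$, which replaces $S_t$ by $S_t\triangle\{v,w\}$. It does not change the horizontal dimers lying in any other cell.
\end{lemma}

\begin{proof}
(a) Here $Q$ is a whole plaquette, and $v,w$ are opposite corners. Say $v$ is the jewel. Let $s$ and $s'$ be the partners of $w$ on floors $t$ and $t+1$. Each is one of the two remaining corners of $Q$, so each is adjacent to $v$.

If $s\neq s'$, then
\[
(v,t),\ (v,t+1),\ (s',t+1),\ (w,t+1),\ (w,t),\ (s,t)
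\]
is an elementary $6$-cycle, since it omits the antipodal vertices $(s,t+1)$ and $(s',t)$. Its first, third and fifth edges are dimers. The trit along it makes $w$ a jewel, and matches $v$ to $s$ on floor $t$ and to $s'$ on floor $t+1$.

If $s=s'$, flip the two dimers above the edge $ws$, so that $w$ and $s$ become jewels. Then flip the vertical dimers at $v$ and $s$, so that $v$ is matched to $s$ on both floors.

(b) The vertices $v$ and $w$ are adjacent. Flip their two vertical dimers.

(c) Again $v$ and $w$ are adjacent. On each of the two floors, either they are matched to each other, or they are matched to the two remaining corners of $Q$ by parallel dimers. In the second case one flip on that floor matches them to each other. After at most two such flips, the edge $vw$ is a dimer on both floors. One more flip makes $v$ and $w$ jewels.

The last assertion holds because every horizontal edge used above lies in $Q$, and hence in no other cell.
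\end{proof}

\subsection{Moves along a path}

\begin{prop}\label{prop:path}
Let
\[
v_0\to Q_1\to v_1\to\cdots\to Q_k\to v_k,\qquad k\geq1,
\]
be a directed path in $\Gamma$ with no repeated node. Suppose that $v_0$ is either a jewel or full in $Q_1$, and that $v_k$ is either a jewel or full in $Q_k$. Then there is a sequence of at most $3k$ moves within floors $t$ and $t+1$ which replaces $S_t$ by $S_t\triangle\{v_0,v_k\}$.
\end{prop}

\begin{proof}
Throughout the proof, $M$ and $\varphi$ refer to the original cover. We record two consequences of \eqref{eq:phi}.

First, for $1\leq i\leq k$ we have $\varphi(v_{i-1},Q_i)=1$ and $\varphi(v_i,Q_i)=-1$. Hence $M(v_{i-1},Q_i)$ and $M(v_i,Q_i)$ both belong to $\{0,2\}$, and
\begin{equation}\label{eq:parity}
M(v_{i-1},Q_i)\neq M(v_i,Q_i)\iff v_{i-1}\text{ and }v_i\text{ have the same parity}.
\end{equation}

Second, for $1\leq i\leq k-1$ we have $\varphi(v_i,Q_i)=-1$ and $\varphi(v_i,Q_{i+1})=1$. Hence one of $M(v_i,Q_i)$ and $M(v_i,Q_{i+1})$ is $2$ and the other is $0$. In particular $v_i$ is not a jewel.

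Order the cells $Q_1,\dots,Q_k$ so that, for each $1\leq i\leq k-1$, the cell in which $v_i$ is full comes before the other cell containing $v_i$. Such an order exists, because these requirements orient the edges of a path, and an orientation of a path has no directed cycle. We process the cells in this order. To process $Q_i$ we apply Lemma~\ref{lem:cell} to $v_{i-1}$, $v_i$ and $Q_i$. We must check that its hypothesis holds at that moment.

Let $v\in\{v_{i-1},v_i\}$. The earlier steps have not changed the horizontal dimers lying in $Q_i$. So if $M(v,Q_i)=2$, then $v$ is still full in $Q_i$. If $M(v,Q_i)=0$, we claim that $v$ is currently a jewel. There are two cases.
\begin{itemize}
\item If $v$ is an endpoint of the path, it was a jewel originally, by assumption. No earlier step has changed this, since each step changes $S_t$ only at the two vertices next to its cell on the path.
\item Otherwise $v$ was full in its other cell, which has already been processed. That step made $v$ a jewel, and no other step has changed this.
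\end{itemize}
By \eqref{eq:parity}, one of the cases (a), (b), (c) of Lemma~\ref{lem:cell} therefore applies.

After all $k$ steps, $S_t$ has been replaced by
\[
S_t\triangle\{v_0,v_1\}\triangle\{v_1,v_2\}\triangle\cdots\triangle\{v_{k-1},v_k\}=S_t\triangle\{v_0,v_k\}.\qedhere
\]
\end{proof}

\section{Gauge functions and convexity}\label{sec:convex}

\subsection{Set up and statement}

The main result of this section is the discrete form of \eqref{eq:continuum}.

\begin{thm}[Convexity]\label{thm:convex}
Let $D$ be admissible, let $\tau$ be a dimer cover of $D\times[n]$, and let $1\leq t\leq n-1$. If
\[
2m(S_t)>m(S_{t-1})+m(S_{t+1}),
\]
then some sequence of at most $3|D|$ moves within floors $t$ and $t+1$ strictly decreases $m(S_t)$.
\end{thm}

The moves come from the following paths.

\begin{definition}
A directed path in $\Gamma$ with no repeated node is \emph{improving} if it goes
\begin{enumerate}[(I)]
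\item from an even jewel to an odd jewel; or
\item from an even jewel to an even exceptional vertex $p$ with $N_p=2$; or
\item from an odd exceptional vertex $q$ with $N_q=2$ to an odd jewel.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:improve}
If there is an improving path, then some sequence of at most $3|D|$ moves within floors $t$ and $t+1$ strictly decreases $m(S_t)$.
\end{lemma}

\begin{proof}
An exceptional vertex lies in only one cell. If its multiplicity is $2$, then it is full in that cell and is not a jewel. So in all three cases the endpoints $v_0,v_k$ of the path are distinct and Proposition~\ref{prop:path} applies. The path has at most $|D|$ cells, which gives the bound on the number of moves.

In case (I), both endpoints are removed from $S_t$. In case (II), $v_0$ is removed and $p$ is added. Since $p$ is the only even exceptional vertex, $m(v_0)=2$ while $m(p)=1$, so $m(S_t)$ decreases by one. Case (III) is the same with the parities exchanged.
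\end{proof}

\subsection{Gauge functions}

\begin{definition}
A \emph{gauge function} for $\varphi$ is a function $H$ from the nodes of $\Gamma$ to $\{0,1\}$ such that
\begin{itemize}
\item $H(x)\leq H(y)$ whenever $x\to y$;
\item $H=1$ at every even jewel;
\item $H=0$ at every odd jewel, and at an even exceptional vertex of multiplicity $2$.
\end{itemize}
\end{definition}

The first condition says that the flow never runs against the gradient of $H$. It takes the place of the relation $\omega=\nabla F(\nabla H)$ in \eqref{eq:gaugePDE}.

\begin{lemma}\label{lem:gauge_exists}
If there is no improving path, then $\varphi$ has a gauge function.
\end{lemma}

\begin{proof}
Let $H$ be the indicator of the set of nodes which can be reached from an even jewel by a directed path, including the even jewels themselves. The first two conditions are immediate. If the third failed at some vertex, a shortest directed path from the even jewels to that vertex would be improving, of type (I) or (II).
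\end{proof}

Write $D^+$ and $D^-$ for the sets of even and odd vertices of $D$.

\begin{prop}\label{prop:gauge_ineq}
If $\varphi$ has a gauge function, then
\begin{equation}\label{eq:half}
2m(S_t\cap D^+)\leq m(S_{t-1}\cap D^-)+m(S_{t+1}\cap D^-).
\end{equation}
\end{prop}

\begin{proof}
Let $H$ be a gauge function. Summation by parts gives
\[
\sum_{x}H(x)\dv\varphi(x)=\sum_{x\to y}\big(H(x)-H(y)\big)\leq0 .
\]
By Lemma~\ref{lem:div}, this says that
\begin{equation}\label{eq:sbp}
\sum_{v\in D^+}H(v)\big(m(v)-N_v\big)\ \leq\ \sum_{v\in D^-}H(v)\big(m(v)-N_v\big).
\end{equation}

Consider the left side. An even jewel has $H(v)=1$ and $N_v=0$, so it contributes $m(v)$. Any other even vertex with $H(v)=1$ has $N_v\leq m(v)$. This is automatic if $m(v)=2$, and follows from the third condition on $H$ if $m(v)=1$. So the left side of \eqref{eq:sbp} is at least $m(S_t\cap D^+)$.

Now consider the right side. An odd vertex with $H(v)=1$ is not a jewel, so by \eqref{eq:N},
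\[
m(v)-N_v=m(v)-2+r(v)\leq\tfrac12\,m(v)\,r(v).
\]
The inequality is an equality if $m(v)=2$. If $m(v)=1$, it reads $r(v)-1\leq r(v)/2$, which holds because $r(v)\leq2$. Since $m(v)r(v)\geq0$ for all $v$, the right side of \eqref{eq:sbp} is at most
\[
\tfrac12\sum_{v\in D^-}m(v)r(v)=\tfrac12\big(m(S_{t-1}\cap D^-)+m(S_{t+1}\cap D^-)\big).\qedhere
\]
\end{proof}

\subsection{Proof of the convexity theorem}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
By Lemma~\ref{lem:improve}, it is enough to show that $2m(S_t)\leq m(S_{t-1})+m(S_{t+1})$ when there is no improving path. In that case Lemma~\ref{lem:gauge_exists} and Proposition~\ref{prop:gauge_ineq} give \eqref{eq:half}.

Now exchange the names ``even'' and ``odd'', keeping the same cells. The conditions in Definition~\ref{def:admissible} are unchanged. The flow $\varphi$ is replaced by $-\varphi$, so every arrow is reversed. Paths of type (I) correspond to paths of type (I), and types (II) and (III) are exchanged. So there is still no improving path, and the same argument gives
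\[
2m(S_t\cap D^-)\leq m(S_{t-1}\cap D^+)+m(S_{t+1}\cap D^+).
\]
Adding this to \eqref{eq:half} proves the claim.
\end{proof}

\section{Connectivity}\label{sec:connect}

\subsection{Removing the vertical dimers}

\begin{prop}\label{prop:flatten}
Let $D$ be admissible. Every dimer cover of $D\times[n]$ can be transformed into one with no vertical dimers by at most $3|D|^2n$ moves.
\end{prop}

\begin{proof}
Consider the nonnegative integer
\[
\Phi=\sum_{t=1}^{n-1}m(S_t).
\]
There are at most $|D|n/2$ vertical dimers and $m\leq2$, so $\Phi\leq|D|n$. If $\Phi=0$ there are no vertical dimers, since $m\geq1$.

Suppose that $\Phi>0$, and let $t$ be the smallest index at which $m(S_t)$ attains its maximum over $0\leq t\leq n$. As $S_0=S_n=\emptyset$, we have $1\leq t\leq n-1$. Moreover $m(S_{t-1})<m(S_t)$ and $m(S_{t+1})\leq m(S_t)$. By Theorem~\ref{thm:convex}, at most $3|D|$ moves decrease $m(S_t)$, and they leave the other sets $S_s$ unchanged. So $\Phi$ decreases by at least one. After at most $|D|n$ repetitions, $\Phi=0$.
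\end{proof}

\subsection{Boxes and cylinders}

\begin{thm}\label{thm:box}
Let $a,b,n\geq1$ with $a$ even. Any two dimer covers of $[a]\times[b]\times[n]$ are joined by a sequence of at most $12a^2b^2n$ flips and trits.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:admissible} and Proposition~\ref{prop:flatten}, at most $3a^2b^2n$ moves remove all dimers parallel to the third axis. Each floor then carries a dimer cover of $[a]\times[b]$.

Regard a floor as a cylinder of height $b$ over the base $[a]\times[1]$, which is also admissible. By Proposition~\ref{prop:flatten} again, at most $3a^2b$ moves inside that floor remove its dimers parallel to the second axis. We do this on each floor.

After at most $3a^2b^2n+3a^2bn\leq6a^2b^2n$ moves, every dimer is parallel to the first axis. There is only one such cover. Since moves are reversible, any two covers are joined through it by at most $12a^2b^2n$ moves.
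\end{proof}

\begin{thm}\label{thm:blocks}
Let $D$ be a finite union of blocks $\{2k-1,2k\}\times\{2l-1,2l\}$, and suppose that the closed unit squares centered at the points of $D$ form a topological disk. Then for every $n$, flips and trits connect the dimer covers of $D\times[n]$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:admissible} and Proposition~\ref{prop:flatten}, it suffices to connect two covers with no vertical dimers. Any two domino tilings of a disk made of unit squares are connected by flips \cite{Thurston,STCR}. Apply this on each floor.
\end{proof}

\subsection{Example: a cover with no flips}

Take $D=[2]\times[3]$ and $n=3$. The cover with
\[
S_1=\{(1,3),(2,1)\},\qquad S_2=\{(1,1),(2,3)\}
\]
is a rotation of one of the two covers of the $3\times3\times2$ box which admit no flip. Its first floor has the horizontal dimers $(1,1)(1,2)$ and $(2,2)(2,3)$, and its second floor has the single horizontal dimer $(1,2)(2,2)$.

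The exceptional vertices are $(1,3)$ and $(2,3)$, so $m(S_1)=m(S_2)=3$ and convexity fails at $t=1$. An improving path is
\[
(1,3)\ \to\ \{1,2\}\times\{2,3\}\ \to\ (2,2)\ \to\ \{2\}\times\{1,2\}\ \to\ (2,1).
\]
In the first cell, a trit moves the jewel from $(1,3)$ to $(2,2)$. In the second, a flip cancels it against the jewel at $(2,1)$. The result has $S_1=\emptyset$.

\subsection{$N$-dimer covers and the critical gauge}

Let $B=[a]\times[b]\times[n]$ with $a$ even.

\begin{cor}\label{cor:N}
For every $N\geq1$, any two $N$-dimer covers of $B$ are joined by at most $12Na^2b^2n$ flips and trits.
\end{cor}

\begin{proof}
By K\"onig's theorem, an $N$-regular bipartite multigraph is a union of $N$ perfect matchings \cite{LP}. So each of the two covers is a sum of $N$ dimer covers. Apply Theorem~\ref{thm:box} to one summand at a time. A move on a summand is also a move on the sum.
\end{proof}

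The multinomial measure gives an $N$-dimer cover $M$ probability proportional to $\prod_e1/M_e!$ \cite{KP,KW}. Consider the lazy Metropolis chain for this measure which proposes a uniformly chosen elementary vector. By Corollary~\ref{cor:N} it is irreducible, so it converges to the multinomial measure from every initial state. For $N=1$ the limit is the uniform measure on dimer covers.

A \emph{fractional cover} of $B$ is a nonnegative function $x$ on edges with $\sum_{e\ni v}x_e=1$ for all $v$. Its entropy is $\Ent(x)=-\sum_ex_e\log x_e$, where $0\log0=0$. The \emph{critical edge weights} of \cite{KP,KW} are the unique fractional cover of the form $x_{uv}=f(u)g(v)$, where $f$ and $g$ are positive functions on the two vertex classes.

\begin{cor}\label{cor:critical}
Suppose that $a,b,n\geq2$. Let $x$ be a fractional cover of $B$ such that $\Ent(x+\varepsilon\chi)\leq\Ent(x)$ whenever $\chi$ is an elementary vector, $\varepsilon>0$ and $x+\varepsilon\chi\geq0$. Then $x$ is given by the critical edge weights.
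\end{cor}

\begin{proof}
We first show that $x$ is positive on every edge. The box has a Hamiltonian cycle, and deleting two vertices of opposite classes from this cycle leaves paths with even numbers of vertices. So every edge of $B$ belongs to some dimer cover. By Birkhoff's theorem \cite{LP}, the support of $x$ contains a dimer cover $\tau$.

Suppose that $x_e=0$. By Theorem~\ref{thm:box}, a sequence of moves leads from $\tau$ to a dimer cover containing $e$. Let $\chi$ be the vector of the first move which uses an edge outside the support of $x$. Then $x>0$ on the edges where $\chi=-1$, and $x=0$ on at least one edge where $\chi=1$. For small $\varepsilon>0$ we get $x+\varepsilon\chi\geq0$ and
\[
\Ent(x+\varepsilon\chi)-\Ent(x)\geq\varepsilon\log(1/\varepsilon)-O(\varepsilon)>0,
\]
a contradiction.

Since $x>0$, we may perturb it in both directions around any unit square. Differentiating at $\varepsilon=0$ shows that the alternating sum of $\log x_e$ around each unit square is zero. Unit squares generate the cycle space of $B$, so the alternating sum vanishes around every cycle. Hence $\log x_{uv}=\log f(u)+\log g(v)$ for some positive functions $f$ and $g$.
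\end{proof}

\section{Open questions}\label{sec:questions}

\begin{question}
For the cube of even side $n$, the largest number of moves needed to join two covers is at least of order $n^4$ by \cite{HLT}, and at most of order $n^5$ by Theorem~\ref{thm:box}. What is the true order? Our argument would give $n^4$ if the improving paths could be chosen with average length $O(n)$.
\end{question}

\begin{question}
The flip and trit chain on a box converges to the uniform measure. Is its mixing time polynomial in the volume?
\end{question}

\begin{question}
We have no connectivity result in dimension $d\geq4$. Is there a number $\ell(d)$ such that alternating cycles of length at most $\ell(d)$ connect the dimer covers of every box in $\Z^d$? The computation in Section~\ref{sec:motivation} holds in every dimension, and the flow of Section~\ref{sec:flow} can be defined with $(d-1)$-dimensional cubes as cells. What fails is Lemma~\ref{lem:cell}, because two vertices of opposite parity in such a cube need not be adjacent.
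\end{question}

\begin{question}
Admissibility is a sufficient condition on the base, but it is a restrictive one. For which disks $D$ do flips and trits connect the covers of $D\times[n]$ for all $n$?
\end{question}

\begin{thebibliography}{FKMS22}

\bibitem[CSW23]{CSW}
N.~Chandgotia, S.~Sheffield and C.~Wolfram.
Large deviations for the 3D dimer model.
arXiv:2304.08468, 2023.

\bibitem[EKLP92]{EKLP}
N.~Elkies, G.~Kuperberg, M.~Larsen and J.~Propp.
Alternating-sign matrices and domino tilings, II.
\emph{J. Algebraic Combin.} 1:219--234, 1992.

\bibitem[FF56]{FF}
L.~R. Ford and D.~R. Fulkerson.
Maximal flow through a network.
\emph{Canad. J. Math.} 8:399--404, 1956.

\bibitem[FHNQ11]{FHNQ}
M.~Freedman, M.~B. Hastings, C.~Nayak and X.-L. Qi.
Weakly coupled non-Abelian anyons in three dimensions.
\emph{Phys. Rev. B} 84:245119, 2011.

\bibitem[FKMS17]{FKMS}
J.~Freire, C.~J. Klivans, P.~H. Milet and N.~C. Saldanha.
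On the connectivity of spaces of three-dimensional domino tilings.
arXiv:1702.00798, 2017.

\bibitem[HLT23]{HLT}
I.~Hartarsky, L.~Lichev and F.~Toninelli.
Local dimer dynamics in higher dimensions.
arXiv:2304.10930, 2023.

\bibitem[KP22]{KP}
R.~Kenyon and C.~Pohoata.
The multinomial tiling model.
\emph{Ann. Probab.} 50, 2022.

\bibitem[KS25]{KS}
C.~J. Klivans and N.~C. Saldanha.
Domino tilings beyond 2D.
arXiv:2507.22625, 2025.

\bibitem[KW25]{KW}
R.~Kenyon and C.~Wolfram.
The multinomial dimer model.
arXiv:2506.12171, 2025.

\bibitem[LP86]{LP}
L.~Lov\'asz and M.~D. Plummer.
\emph{Matching Theory}.
North-Holland, 1986.

\bibitem[McC97]{McCann}
R.~J. McCann.
A convexity principle for interacting gases.
\emph{Adv. Math.} 128:153--179, 1997.

\bibitem[MS14]{MS2}
P.~H. Milet and N.~C. Saldanha.
Domino tilings of three-dimensional regions: flips, trits and twists.
arXiv:1410.7693, 2014.

\bibitem[MS15]{MS1}
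P.~H. Milet and N.~C. Saldanha.
Flip invariance for domino tilings of three-dimensional regions with two floors.
\emph{Discrete Comput. Geom.} 53:914--940, 2015.

\bibitem[Sal19]{Sal1}
N.~C. Saldanha.
Domino tilings of cylinders: the domino group and connected components under flips.
arXiv:1912.12102, 2019.

\bibitem[Sal20]{Sal2}
N.~C. Saldanha.
Domino tilings of cylinders: connected components under flips and normal distribution of the twist.
arXiv:2007.09500, 2020.

\bibitem[STCR95]{STCR}
N.~C. Saldanha, C.~Tomei, M.~A. Casarin and D.~Romualdo.
Spaces of domino tilings.
\emph{Discrete Comput. Geom.} 14:207--233, 1995.

\bibitem[Thu90]{Thurston}
W.~P. Thurston.
Conway's tiling groups.
\emph{Amer. Math. Monthly} 97:757--773, 1990.

\end{thebibliography}

\end{document}
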